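# MAASS WAVE FORMS WITH INTEGER FOURIER COEFFICIENTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-zero Maass cusp form on a congruence group with integer Fourier coefficients has Laplace eigenvalue $1/4$. The form need not be a Hecke eigenform, so the Hecke fields involved have arbitrary degree. The result was known in degree one (Sarnak), and in degree two except for $\mathbf Q(\sqrt5)$ (Brumley). It follows that the modular symbols of Maass forms for $SL(2,\mathbf Z)$ admit no lattice stable under the normalized Hecke operators. In sec. 1 we show that the only case not coming from a solvable Galois representation leads to $\mathbf Q(\sqrt5)$. In sec. 2 we settle that case by means of a residual Eisenstein series on $E_8$.

## §0. Introduction

**0.1. Lattices in the classical theory.** The space of holomorphic cusp forms of a given weight for $SL(2,\mathbf Z)$ contains a lattice stable under all Hecke operators. One can find such a lattice through Fourier expansions, or through period polynomials and modular symbols. It makes the Hecke eigenvalues algebraic integers whose conjugates again belong to cusp forms, and it underlies the $p$-adic interpolation of critical values [Ma1].

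Lewis and Zagier [LZ] attached period functions to Maass cusp forms. From these Manin [Ma2] built modular symbols with a Hecke action, taking the $p$-adic theory as a model. The first arithmetic question about such symbols is whether the lattice survives. We answer it for the unitary normalization of the Hecke operators.

**0.2. Maass forms with integer coefficients.** Let $u$ be a Maass cusp form on a congruence subgroup of $SL(2,\mathbf Z)$, with $\Delta u=s(1-s)u$. If $h$ is the width of the cusp $\infty$, then
$$
u(x+iy)=\sqrt y\,\sum_{n\ne0}a(n)K_{s-1/2}(2\pi|n|y/h)\,e^{2\pi inx/h}. \tag{0.1}
$$
We normalize the Hecke operators so that a newform with $a(1)=1$ has eigenvalues $\lambda(m)=a(m)$. In the notation of [Ma2] they are $m^{-1/2}T_m$.

Integer coefficients do occur. Take the newform of an even irreducible two-dimensional Artin representation with solvable image, and sum its Galois conjugates. All these examples have eigenvalue $1/4$.

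**0.2.1. Theorem.** *If $u\ne0$ and all $a(n)$ are rational integers, then $s(1-s)=1/4$.*

**0.2.2. Corollary.** *Let $V\neq0$ be the span of finitely many Hecke–Maass cusp forms for $SL(2,\mathbf Z)$, with arbitrary Laplace eigenvalues. Then the trace of $m^{-1/2}T_m$ on $V$ is non-integral for infinitely many $m$. In particular, there is no basis of $V$ in which all these operators have integer matrices. The same holds for the corresponding Hecke modules of period functions and of modular symbols.*

**0.3. Integral automorphic representations.** We work over any number field $F_0$. Let $\pi$ be a cuspidal representation of $GL(2,\mathbf A_{F_0})$ with central character of finite order. At an unramified place $v$ of norm $q_v$, let $g_v\in GL(2,\mathbf C)$ be its Satake parameter, and put $\lambda_v=\operatorname{tr}g_v$.

Call $\pi$ *integral* if the following conditions hold outside a finite set of places.

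(i) The $\lambda_v$ are algebraic integers of one number field.

(ii) For each $\sigma\in\operatorname{Aut}\mathbf C$ there is a cuspidal representation $\pi^\sigma$ with Satake parameters $\sigma(g_v)$.

We call the $\pi^\sigma$ the *conjugates* of $\pi$. Put $\varphi=(1+\sqrt5)/2$.

**0.3.1. Theorem.** *Let $\pi$ be integral. Then its Langlands parameter at every archimedean place is trivial on $\mathbf C^*$, and $g_v$ has finite order for all but finitely many $v$. Moreover, one of the following holds.*

*(a) $\pi$ is attached to an Artin representation with solvable image.*

*(b) After base change through a tower of cyclic extensions, $\pi$ has trivial central character and exactly two conjugates, and for all but finitely many $v$*
$$
\lambda_v\in\{0,\ \pm1,\ \pm2,\ \pm\varphi,\ \pm\varphi^{-1}\}. \tag{0.2}
$$

The numbers (0.2) are the traces of the binary icosahedral group. The theorem is an instance of the conjecture that arithmetic Hecke eigenvalues force an algebraic infinitesimal character, cf. [BuGe].

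**0.4. Earlier work.** Sarnak [Sa] proved Theorem 0.2.1 for Hecke eigenforms. Brumley [Br] treated conjugate pairs of eigenforms over a quadratic field other than $\mathbf Q(\sqrt5)$.

For $\mathbf Q(\sqrt5)$, Booker [Bo] obtained the expected value distribution. He showed that the eigenvalue is $1/4$ *provided* that a certain exceptional set of primes is finite, or that the symmetric fifth power is automorphic. He built on Ramakrishnan's study of icosahedral forms, which also requires a hypothesis on the symmetric fifth power ([Ra2], [Ra3]).

We remove both the restriction on the degree and these hypotheses.

**0.5. The method.** Rankin–Selberg theory shows that non-isomorphic conjugates have uncorrelated Hecke eigenvalues. Playing such mean values against integrality goes back to [DS] and [Sa]. We combine them with Siegel's bound for the trace of a totally positive algebraic integer, and find that a non-solvable form has only two conjugates after a suitable base change.

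Mean values cannot detect a sparse set of primes at which (0.2) fails. To exclude it, we attach to the two conjugates an Eisenstein series on $E_8$ and show that it has a pole. The local components of the residue are unitary, whereas an exceptional prime would give a non-unitary one.

This use of unitarity is an idea of Kim [Ki1], who applied it to rule out poles. The parabolic subgroup is the one used by Kim and Shahidi [KS2] for their bound towards the Ramanujan conjecture.

**0.6. What is not proved.** In case (b) we do not construct a Galois representation. Our arguments use the unitary normalization, and say nothing about integrality of the numbers $\sqrt m\,\lambda(m)$. They also use condition (ii), so they do not prove that any individual Hecke eigenvalue is transcendental.

**0.7. A summary of the cases.** Suppose that (a) fails, and let $d$ be the number of conjugates after the base change of sec. 1.3.

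| Case | Outcome | Section |
|---|---|---|
| $d=1$ | impossible, as in [Sa] | 1.5 |
| $d\ge3$ | impossible | 1.5 |
| $d=2$ | the Hecke field is $\mathbf Q(\sqrt5)$, as in [Br] | 1.6 |
| $d=2$, field $\mathbf Q(\sqrt5)$ | (0.2) holds, and the eigenvalue is $1/4$ | 2.5 |

## §1. The number of conjugates

**1.1. From Fourier coefficients to conjugates.** We first reduce the statements of sec. 0.2 to Theorem 0.3.1.

**1.1.1. Lemma.** *Let $\pi_1,\dots,\pi_r$ be distinct cuspidal representations of $GL(2,\mathbf A_{\mathbf Q})$, with central characters $\omega_j$ of finite order and Hecke eigenvalues $\lambda_j(m)$. Let $c_j\in\mathbf C^*$. Suppose that $A(m)=\sum_jc_j\lambda_j(m)$ is an integer for all $m$ prime to some $N$. Then each $\pi_j$ is integral.*

**Proof.** We may assume that all ramified primes divide $N$. The $\lambda_j$ are linearly independent on the integers prime to any multiple $M$ of $N$. Indeed, take a shortest relation, over all $M$. By strong multiplicity one, two of the $\lambda_j$ in it differ at a prime power $p^k$ prime to $M$. Comparing the relation at $m$ and at $p^km$ gives a shorter one on the integers prime to $pM$.

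Choose $m_1,\dots,m_r$ prime to $N$ such that $P=(\lambda_j(m_i))$ is invertible. Choose $m'_1,\dots,m'_r$ prime to $N\prod m_i$ such that $P'=(\lambda_j(m'_k))$ is invertible. For $n$ prime to $M=N\prod m_im_i'$, the matrix
$$
H(n)=\big(A(nm_im'_k)\big)_{i,k}=P\operatorname{diag}\big(c_j\lambda_j(n)\big)\,{}^tP'
$$
has integer entries. Hence the commuting matrices
$$
H(n)H(1)^{-1}=P\operatorname{diag}\big(\lambda_j(n)\big)P^{-1}
$$
are rational, with common denominator $D=\det H(1)$. So, on the integers prime to $M$, the functions $\lambda_j$ take values in a number field and are permuted by $\operatorname{Aut}\mathbf C$. Also, all $D\lambda_j(n)$ are algebraic integers.

Suppose that $\lambda_j(p)$, with $p\nmid M$, had valuation $-\delta<0$ at some finite place. The recursion
$$
\lambda_j(p^{k+1})=\lambda_j(p)\lambda_j(p^k)-\omega_j(p)\lambda_j(p^{k-1})
$$
would give $\lambda_j(p^k)$ valuation $-k\delta$, which is impossible for large $k$. This proves the lemma.

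**1.1.2. Deduction of Theorem 0.2.1 and Corollary 0.2.2.** After rescaling the variable, we may assume that $u$ lives on $\Gamma_1(N)$. Write $u=\sum u_j$, where the $u_j\neq0$ are eigenforms of the Hecke operators prime to $N$ and belong to distinct representations $\pi_j$.

If all prime factors of $n_0$ divide $N$, and $m>0$ is prime to $N$, then $a_j(n_0m)=a_j(n_0)\lambda_j(m)$. Choose such an $n_0$ with $a_1(n_0)\ne0$, and apply the lemma to $A(m)=a(n_0m)$, omitting the zero terms. Then $\pi_1$ is integral, and Theorem 0.3.1 gives $s=1/2$.

The traces in the corollary are $\sum_j\lambda_j(m)$. If only finitely many were non-integral, the lemma would apply. But $SL(2,\mathbf Z)$ has no cusp form of eigenvalue $1/4$.

**1.2. Preliminaries I: functoriality.** We use the following results, valid over every number field. All cuspidal representations are unitary.

(A) For $k\le4$ the symmetric power $\operatorname{Sym}^k\pi$ is automorphic, with the expected parameters at unramified and archimedean places ([GJ], [KS1], [Ki2]). Call $\pi$ *general* if all these lifts are cuspidal. Otherwise $\pi$ is attached to a representation of the Weil group which is dihedral (induced from a character), tetrahedral or octahedral ([KS1], [KS2]). Conversely, all such representations are automorphic ([La2], [Tu]).

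(B) The eigenvalues of $g_v$ have absolute values $q_v^{\pm\tau_v}$ with $0\le\tau_v\le1/9$ ([KS2]).

(C) If $\pi$ and $\pi'$ have the same adjoint lift, they are twists of each other. If they are non-dihedral and not twists of each other, there is a cuspidal representation $\pi\boxtimes\pi'$ of $GL(4)$ with parameters $g_v\otimes g'_v$ ([Ra1]).

(D) For cuspidal $\Pi,\Pi'$ on general linear groups, the partial $L$-function $L^S(s,\Pi\times\Pi')$ converges absolutely for $\operatorname{Re}s>1$ and satisfies the standard functional equation. At $s=1$ it has a simple pole if $\Pi'\cong\Pi^\vee$, and is finite and non-zero otherwise ([JS], [Sh]).

(E) Consider a cyclic extension of prime degree $l$, with associated character $\eta$. The base change of a cuspidal $\Pi$ on $GL(n)$ is cuspidal unless $\Pi\cong\Pi\otimes\eta$. In that case it is a sum of $l$ cuspidal representations of $GL(n/l)$ ([AC], Ch. 3).

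**1.3. A reduction.** Let $\pi$ be integral. It has finitely many conjugates.

**1.3.1. Lemma.** *If some conjugate of $\pi$ is not general, then $\pi$ is attached to an Artin representation with solvable image.*

**Proof.** Suppose that a conjugate is dihedral. This means that its Hecke eigenvalues vanish at almost all primes inert in some quadratic extension. So all conjugates are dihedral, and hence tempered.

The eigenvalues of $g_v$ are then algebraic integers of bounded degree, with all conjugates on the unit circle. By Kronecker's theorem they are roots of unity of bounded order. Thus $\pi$ is induced from a character of finite order.

Suppose next that $\pi^\sigma$ is attached to a tetrahedral or octahedral $\rho$. Since $\det\rho$ has finite order, $\rho$ has finite image. By (A) and strong multiplicity one, $\pi$ is attached to $\sigma^{-1}\circ\rho$.

**1.3.2. Lemma.** *A general representation remains general under cyclic base change of prime degree.*

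**Proof.** Let $\omega$ be the central character. Put $A=\operatorname{Sym}^2\pi\otimes\omega^{-1}$ and $B=\operatorname{Sym}^4\pi\otimes\omega^{-2}$. For a non-trivial character $\eta$ of finite order, the function
$$
L^S(s,A\times A\otimes\eta)=L^S(s,\eta)\,L^S(s,A\otimes\eta)\,L^S(s,B\otimes\eta)
$$
has no pole at $1$. By (E), both $\pi$ and $A$ stay cuspidal over the extension $E$. So $\pi_E$ is not dihedral.

Again by (E), $B_E$ is cuspidal or a sum of five characters. Thus the pole of $L^S(s,B_E\times B_E)$ at $1$ has order $1$ or at least $5$. For tetrahedral or octahedral $\pi_E$ its order would be $3$ or $2$, from the decompositions $5=1+1+3$ and $5=2+3$. This proves the lemma.

By Lemma 1.3.1 we may assume that all conjugates of $\pi$ are general. Base change replaces each $g_v$ by a power, so it preserves integrality. Pass through a tower of cyclic extensions to a totally complex field over which the central character is trivial.

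If two distinct conjugates now have the same symmetric square, they differ by a quadratic character, by (C). Over the corresponding quadratic extension the number of conjugates drops. After finitely many steps we reach the following situation.

*(∗) The field $F$ is totally complex. The conjugates $\pi_1,\dots,\pi_d$ over $F$ are general, have trivial central character, and have pairwise non-isomorphic symmetric squares.*

Fix a finite set $S$ of places of $F$, containing the archimedean ones, outside which all $\pi_j$ are unramified and conditions (i), (ii) of sec. 0.3 hold.

**1.4. Preliminaries II: mean values.** Regard the Hecke eigenvalue $\lambda_j$ of $\pi_j$ as a real function of $v\notin S$, and put $y_j=\lambda_j^2$. The Hecke eigenvalues of the second, third and fourth symmetric powers are respectively
$$
a_j=y_j-1,\qquad c_j=\lambda_j^3-2\lambda_j,\qquad b_j=y_j^2-3y_j+1 .
$$
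Let $\tau_v$ now denote the largest of the exponents in (B) for $\pi_1,\dots,\pi_d$. Then $q_v^{8\tau_v}\ll1+\sum_j b_j(v)^2$. So (D), followed by (B), gives
$$
\sum_vq_v^{8\tau_v-s}<\infty\quad(s>1),\qquad
\sum_v\sum_{m\ge2}q_v^{m(8\tau_v-1)}\ll\sum_vq_v^{8\tau_v-10/9}<\infty. \tag{1.1}
$$

For a function $f$ with $|f|\ll1+\sum y_j^4$, define
$$
\langle f\rangle=\lim_{s\to1+}\ \frac{\sum_vf(v)q_v^{-s}}{\sum_vq_v^{-s}} .
$$
The quotient is bounded by (D), and we take the limit along a fixed ultrafilter. By (1.1), prime powers make a bounded contribution to the logarithms of the Rankin–Selberg functions of our symmetric powers. Hence (D) yields the following rule.

*Orthogonality.* For $0\le k,l\le4$, the product of the Hecke eigenvalues of $\operatorname{Sym}^k\pi_i$ and $\operatorname{Sym}^l\pi_j$ has mean $1$ if these representations are isomorphic, and mean $0$ otherwise.

In particular,
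$$
\langle y_j\rangle=1,\qquad\langle y_j^2\rangle=2,\qquad\langle y_j^3\rangle=5,\qquad\langle a_ia_j\rangle=\delta_{ij}. \tag{1.2}
$$
The *density* of a set of places is the mean of its characteristic function. By Hölder's inequality, a set of density zero contributes nothing to $\langle f\rangle$ when $|f|\ll1+\sum y_j^3$.

**1.5. Theorem.** *In the situation (∗) we have $d=2$.*

**Proof.** *Case 1: $d=1$.* Then $y=y_1$ is the square of a rational integer, so $y(y-1)(y-4)\ge0$. By (1.2) the mean of this function is $5-10+4=-1$, a contradiction.

*Case 2: $d\ge3$.* At each place, $y_1,\dots,y_d$ run through the conjugates of a totally non-negative algebraic integer $y$, each equally often. Put
$$
t=\frac1d\sum_ja_j,\qquad\text{so that}\qquad\langle t\rangle=0,\quad\langle t^2\rangle=\frac1d .
$$
If $y=0$ then $t=-1$, and if $y=1$ then $t=0$.

By Siegel's theorem [Si], the conjugates of a totally positive algebraic integer other than $1$ have average at least $3/2$. So $t\ge1/2$ in all remaining cases. For $d=3$ this improves to $t\ge2/3$, because $3t\in\mathbf Z$.

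Put $\theta=2/3$ if $d=3$, and $\theta=1/2$ if $d\ge4$. Then $d\theta\ge2$. The function $(t+1)(t-\theta)$ equals $-\theta$ where $y=1$, and is non-negative elsewhere. Its mean is $1/d-\theta$. Hence the density $\delta$ of the places with $y=1$ satisfies
$$
\delta\ge1-\frac1{d\theta}\ge\frac12 . \tag{1.3}
$$

Now consider $(1-b_j)^2=y_j^2(3-y_j)^2$. By orthogonality its mean is $2$. The places with $y=1$ contribute $4\delta\ge2$, so all other places contribute $0$.

The sum $\sum_jy_j^2(3-y_j)^2$ is a positive rational integer whenever $y$ is irrational. Thus $y$ is rational outside a set of density zero, and $\langle(a_1-a_2)^2\rangle=0$. By (1.2) this mean equals $2$. This contradiction proves the theorem.

**1.6. The quadratic case.** Write $\pi,\pi'$ for the two conjugates, and $\lambda,\lambda'$, $y,y'$, etc. for their data. The numbers $\lambda_v$ generate a real quadratic field $K$, and $\lambda'_v$ is the conjugate of $\lambda_v$. The next statement is close to results of [Br] and [Bo].

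**1.6.1. Proposition.** *We have $K=\mathbf Q(\sqrt5)$ and $\operatorname{Sym}^3\pi\cong\operatorname{Sym}^3\pi'$. Every $v\notin S$ is of one of two kinds:*

- *rational: $\lambda_v=\lambda'_v\in\mathbf Z$;*
- *golden: $\{\lambda_v,\lambda'_v\}=\pm\{\varphi,-\varphi^{-1}\}$.*

*The golden places have density $2/5$. The rational places contribute $2/5$ to $\langle y\rangle$.*

**Proof.** Put $T=\lambda+\lambda'$ and $D=(\lambda-\lambda')^2$. Then
$$
(\lambda-\lambda')(c-c')=D\,(\lambda^2+\lambda\lambda'+\lambda'^2-2)=D\Big(\frac{3T^2+D}{4}-2\Big). \tag{1.4}
$$
If $D\ne0$ then $D\ge5$, so the integer $(3T^2+D)/4$ is at least $2$. Thus (1.4) is a non-negative integer, which vanishes only when $c=c'$. Its mean is zero by orthogonality.

Hence $c=c'$ outside a set of density zero, and $\langle(c-c')^2\rangle=0$. By orthogonality the symmetric cubes are isomorphic. Therefore $c=c'$ at *every* $v\notin S$.

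It follows that at each place either $D=0$, or $(T,D)$ is one of $(0,8)$, $(\pm1,5)$. So $K$ is $\mathbf Q(\sqrt2)$ or $\mathbf Q(\sqrt5)$. In the first case $y=y'$ at all places, contrary to (∗).

Finally, $\langle D\rangle=2$, and $D=5$ at golden places, so these have density $2/5$. There $y+y'=3$, and the last assertion follows from $\langle y+y'\rangle=2$.

## §2. A residual Eisenstein series on $E_8$

We keep the notation of sec. 1.6. Call a rational place *exceptional* if $|\lambda_v|\ge3$. At such a place both $g_v$ and $g'_v$ are conjugate to the same matrix
$$
\pm\operatorname{diag}(q_v^{\tau_v},q_v^{-\tau_v}),\qquad0<\tau_v\le1/9. \tag{2.1}
$$
We will show that there are no exceptional places.

**2.1. Coordinates.** Let $G$ be the split group of type $E_8$. We identify its roots with its coroots. In $\mathbf R^8$ they are the vectors $\pm\varepsilon_i\pm\varepsilon_j$, and the vectors $\frac12(\pm,\dots,\pm)$ with an even number of minus signs. The following roots have the Cartan matrix of $E_8$ in Bourbaki's numbering, and we take them as simple roots:
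$$
\begin{aligned}
\alpha_1&=\varepsilon_6-\varepsilon_2, &\alpha_2&=\tfrac12(+,+,-,+,-,+,-,-),\\
\alpha_3&=\tfrac12(+,+,+,-,-,-,+,-), &\alpha_4&=\varepsilon_5-\varepsilon_1,\\
\alpha_5&=\varepsilon_8-\varepsilon_5, &\alpha_6&=\varepsilon_1+\varepsilon_5,\\
\alpha_7&=\tfrac12(-,-,+,+,-,-,-,-), &\alpha_8&=\varepsilon_7-\varepsilon_3 .
\end{aligned}
$$
Let $P=MN$ be the maximal parabolic subgroup obtained by omitting $\alpha_5$. The centre of $M$ is $\mathbf G_m$, and its adjoint group is $PGL(5)\times PGL(4)$. Dually, the derived group of $\widehat M$ is $SL(5)\times SL(4)$. Put
$$
\varpi=(0,1,2,3,0,1,2,1),\qquad\xi=(0,0,0,0,2,2,2,-6). \tag{2.2}
$$
Then $\varpi$ is the fundamental weight dual to $\alpha_5$.

The vector $\xi$ is orthogonal to $\varpi$. It takes the value $2$ on $\alpha_1,\dots,\alpha_4$, and the values $2,0,2$ on $\alpha_6,\alpha_7,\alpha_8$. So $\xi$ is the cocharacter of $SL(5)\times SL(4)$ with weights
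$$
(4,2,0,-2,-4),\qquad(2,0,0,-2). \tag{2.3}
$$
From (2.2) we see that $|(\alpha,\xi)|\le8$ for every root $\alpha$.

For $\chi\in\mathbf R^8$, let $V(\chi)$ be the irreducible spherical representation of $G(F_v)$ with Satake parameter $q_v^{\chi}$. The trivial representation corresponds to the half sum of the positive roots.

**2.2. Theorem.** *If $v$ is exceptional, then $V(\varpi+\tau_v\xi)$ is unitary.*

**Proof.** *Step 1: the Eisenstein series.* By (∗) and (C), the representations $\operatorname{Sym}^4\pi$ and $\pi\boxtimes\pi'$ are cuspidal with trivial central characters. The map $M\to PGL(5)\times PGL(4)$ is surjective on rational and on adelic points. Pulling back, we get a cuspidal representation $\Sigma$ of $M(\mathbf A_F)$, trivial on the centre, with Satake parameters
$$
(\operatorname{Sym}^4g_v,\ g_v\otimes g'_v)\in SL(5,\mathbf C)\times SL(4,\mathbf C).
$$
At an exceptional place this parameter is $q_v^{\tau_v\xi}$, by (2.1) and (2.3). At all other $v\notin S$ it has finite order.

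Form the Eisenstein series of $\operatorname{Ind}_P^G(\Sigma\otimes|\varpi|^s)$, using sections that are spherical outside $S$. By Langlands' formula ([La1], [Sh]), the intertwining operator in the constant term is the product of the local operators at $S$ and the scalar
$$
C(s)=\prod_{i=1}^5\frac{L^S(is,\Sigma,r_i)}{L^S(1+is,\Sigma,r_i)} . \tag{2.4}
$$
Here $r_i$ is the representation of $\widehat M$ on the root spaces with $(\alpha,\varpi)=i$. In particular $r_1=\Lambda^2\mathbf C^5\otimes\mathbf C^4$. We may ignore duals, since all our parameters are self-dual.

*Step 2: a pole at $s=1$.* The eigenvalues of every $r_i$ at $v$ have absolute value at most $q_v^{8\tau_v}$. By (1.1), all $L^S(s,\Sigma,r_i)$ converge absolutely for $\operatorname{Re}s>1$. So all factors of (2.4) other than $L^S(s,\Sigma,r_1)$ are finite and non-zero at $s=1$.

Again by (1.1), as $s\to1+$ we have
$$
\log L^S(s,\Sigma,r_1)=\sum_{v\notin S}\operatorname{tr}r_1(v)\,q_v^{-s}+O(1).
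$$
The decomposition $\Lambda^2\operatorname{Sym}^4=\operatorname{Sym}^6\oplus\operatorname{Sym}^2$ gives
$$
\operatorname{tr}r_1=\lambda\lambda'\,(y-2)(y^2-3y+1). \tag{2.5}
$$
This vanishes at golden places. At rational places $\lambda\lambda'=y\in\{0,1,4,9,\dots\}$, and so $\operatorname{tr}r_1\ge y$. By Proposition 1.6.1, the non-negative function (2.5) has mean at least $2/5$. Hence $|C(s)|\to\infty$ as $s\to1+$.

A local intertwining operator is meromorphic in $s$ and does not vanish identically at any point, as one sees on sections supported in the open Bruhat cell ([Sh]). So for a suitable section the constant term, and with it the Eisenstein series, has a pole at $s=1$.

*Step 3: the residue.* For cuspidal data on a maximal parabolic subgroup, the poles with $\operatorname{Re}s>0$ are simple and their residues are square integrable ([MW], IV.3.11). We obtain a non-zero $\Phi\in L^2(G(F)\backslash G(\mathbf A_F))$.

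At an exceptional place, $\Phi$ is a spherical Hecke eigenfunction with parameter $q_v^{\varpi+\tau_v\xi}$. Its normalized matrix coefficient is the zonal spherical function with this parameter. That function is therefore positive definite, which proves the theorem.

**2.3. Preliminaries III: spherical representations.** We need two results on split $p$-adic groups. Let $L$ be a Levi subgroup, and let $\rho_L$ be the half sum of its positive roots. Consider a real parameter
$$
\chi=\rho_L+\nu,\qquad\nu\text{ orthogonal to the roots of }L.
$$
Let $\{e,h,f\}$ be a principal $\mathfrak{sl}_2$-triple of $\widehat L$ with $h=2\rho_L$. Denote by $\mathfrak g_j$ the $j$-eigenspace of $\operatorname{ad}\chi$ in the Lie algebra of the dual group. Then $e\in\mathfrak g_1$. Call $e$ *open* if $[\mathfrak g_0,e]=\mathfrak g_1$. In that case the orbit of $e$ is the nilpotent orbit attached to $\chi$ in [Ba].

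(I) *Irreducibility.* In $E_8$, suppose that $e$ is open and that the centralizer of $\{e,h,f,\nu\}$ in the dual group is connected. Then $V(\chi)$ is the whole representation induced from the unramified character $\nu$ of $L$. This is a special case of a criterion deduced in [BaMo1] from [KL]; see [Ba], sec. 1.

(U) *A bound for orthogonal groups.* In split $SO(2n)$, suppose that $e$ is open and that the spherical representation with parameter $\chi$ is unitary. Then all standard coordinates of $\nu$ have absolute value less than $1$. This is part of the classification of the spherical unitary dual ([Ba], sec. 3; see also [BaMo2], [MuTa]).

**2.4. Theorem.** *For $0<\tau\le1/6$ the representation $V(\varpi+\tau\xi)$ is not unitary.*

The whole spherical unitary dual of $E_8$ is determined in [BaCi]. For this one segment we give a direct reduction to (U).

**Proof.** Let $L$ be the Levi subgroup of type $D_4+A_2$ with roots $\pm\varepsilon_i\pm\varepsilon_j$ for $i,j\le4$ and $\varepsilon_i-\varepsilon_j$ for $5\le i,j\le7$. Take $\rho_L=(0,1,2,3,-1,0,1,0)$. By (2.2),
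$$
\varpi+\tau\xi=\rho_L+\nu,\qquad\nu=(0,0,0,0,x,x,x,w),\quad x=1+2\tau,\quad w=1-6\tau .
$$

*Step 1: $e$ is open.* Group the roots outside $L$ according to the linear form in $(x,w)$ which they define. Each group spans a module over $\{e,h,f\}$. Write $[n]$ for the irreducible module of dimension $n$. Each of the three $8$-dimensional representations of $D_4$ restricts to $[7]+[1]$. Up to sign there are nine forms:

| Linear forms | Their values | Module for each form |
|---|---|---|
| $x,\ \frac{x+w}2,\ \frac{x-w}2$ | $1+2\tau,\ \ 1-2\tau,\ \ 4\tau$ | $[3]\otimes([7]+[1])=[9]+[7]+[5]+[3]$ |
| $2x,\ x+w,\ x-w$ | $2+4\tau,\ \ 2-4\tau,\ \ 8\tau$ | $[3]$ |
| $w,\ \frac{3x-w}2,\ \frac{3x+w}2$ | $1-6\tau,\ \ 1+6\tau,\ \ 2$ | $[7]+[1]$ |

These account for all $3(24+3+8)=120-15$ pairs of opposite roots outside $L$.

The map $\operatorname{ad}e:\mathfrak g_0\to\mathfrak g_1$ is onto unless some lowest weight vector lies in $\mathfrak g_1$. This happens exactly when a form whose module contains $[n]$ takes the value $\pm(n+1)/2$. The forbidden absolute values in the three rows are therefore $\{2,3,4,5\}$, $\{2\}$ and $\{1,4\}$. None is attained for $0<\tau\le1/6$.

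*Step 2: the centralizer is connected.* Let $Z$ be the centralizer of $\{e,h,f,\nu\}$. It is reductive and contains the centre $T$ of $\widehat L$, a two-dimensional torus. The centralizer of $T$ in $Z$ lies in $\widehat L$ and commutes with a principal triple, so it equals $T$. Thus $T$ is a maximal torus of $Z$, and $Z=Z^0N_Z(T)$.

The group $N_Z(T)/T$ acts faithfully on the $(x,w)$-plane and fixes $\nu$. It permutes the forms of the first row up to sign, since only they have $24$-dimensional weight spaces.

For $0<\tau<1/6$ these forms take distinct positive values at $\nu$, so $N_Z(T)=T$. For $\tau=1/6$ their values are $4/3,2/3,2/3$, so $N_Z(T)/T$ has order at most two. In that case $w=0$, and the modules $[1]$ belonging to $\pm w$ lie in $\operatorname{Lie}Z$. Hence $Z^0$ already has a non-trivial Weyl group. In both cases $Z=Z^0$.

*Step 3: deformation.* By (I), all $V(\varpi+\tau\xi)$ with $0<\tau\le1/6$ are fully induced from $L$. They therefore act on one space of functions on the maximal compact subgroup. Since $-1$ lies in the Weyl group, each has a non-degenerate invariant Hermitian form, which we normalize on the spherical vector.

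These forms vary continuously with $\tau$. Indeed, take the vectors fixed by a congruence subgroup. Locally in $\tau$ they have a basis obtained by applying fixed elements of the Hecke algebra to the spherical vector. The Gram matrix of this basis is given by the zonal spherical function.

So the signatures do not depend on $\tau$, and it suffices to treat $\tau=1/6$.

*Step 4: the end point.* At $\tau=1/6$ the parameter is
$$
\chi=\big(0,1,2,3,\tfrac13,\tfrac43,\tfrac73,0\big).
$$
It lies in the span of the roots $\pm\varepsilon_i\pm\varepsilon_j$ with $i,j\le7$. These define a Levi subgroup $L'\supset L$ of type $D_7$. By induction in stages, $V(\chi)$ is induced from an irreducible spherical representation $J$ of $L'$ with trivial central character.

The first coordinate of $\chi$ is zero, so $\chi$ is conjugate to $-\chi$ under the Weyl group of $L'$. Hence $J$ is Hermitian, and the form on $V(\chi)$ is induced from the form on $J$. If $V(\chi)$ were unitary, $J$ would be unitary too.

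Now $J$ factors through the adjoint group of $L'$. Pulling back its spherical function, we would get a unitary spherical representation of $SO(14)$ with parameter
$$
(0,1,2,3,-1,0,1)+\big(0,0,0,0,\tfrac43,\tfrac43,\tfrac43\big).
$$
The only roots of $D_7$ with value $1$ on this parameter are the six simple roots of $L$, so $e$ is open. Since $4/3>1$, this contradicts (U). The theorem is proved.

**2.5. Proof of Theorem 0.3.1.** In case (a) all assertions are clear. Otherwise we are in the situation (∗), with $d=2$.

*Step 1: finite places.* Since $1/9<1/6$, Theorems 2.2 and 2.4 show that no place is exceptional. With Proposition 1.6.1, this gives (0.2) for every $v\notin S$. So these $g_v$ have finite order, and the same follows for almost all places of $F_0$.

*Step 2: an identity of $L$-functions.* Let $z^{\pm1}$ be the eigenvalues of $g_v$. At a rational place $g'_v\sim g_v$, and $z^4=1$ or $z^6=1$. At a golden place $z^{10}=1$, and $g'_v$ has eigenvalues $z^{\pm3}$. In both cases a comparison of eigenvalues gives
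$$
\operatorname{Sym}^5g_v\sim g_v\otimes\operatorname{Sym}^2g'_v .
$$
Consequently
$$
L^S(s,\pi\times\operatorname{Sym}^4\pi)=L^S(s,\operatorname{Sym}^3\pi)\,L^S(s,\pi\times\operatorname{Sym}^2\pi'). \tag{2.6}
$$

*Step 3: archimedean places.* As in [Ra2] and [Bo], the identity (2.6) determines the components at infinity. At a complex place write $\pi_v=\mu_v\boxplus\mu_v^{-1}$, with $\mu_v(z)=z^{k_v}\bar z^{\,l_v}$. The character group of $\mathbf C^*$ is torsion free, so the equality of symmetric cubes gives $\pi'_v\cong\pi_v$.

Hence the quotient of the archimedean $\gamma$-factors of the two sides of (2.6) is
$$
R(s)=\prod_{v\mid\infty}\frac{\gamma(s,\mu_v^5)\,\gamma(s,\mu_v^{-5})}{\gamma(s,\mu_v)\,\gamma(s,\mu_v^{-1})}.
$$
For $\mu=z^k\bar z^{\,l}$, the ratio $\gamma(s+1,\mu)/\gamma(s,\mu)$ equals $1/((s+k)(s+l))$ times a constant independent of $\mu$. Therefore
$$
\frac{R(s+1)}{R(s)}=\prod_{v\mid\infty}\frac{(s^2-k_v^2)(s^2-l_v^2)}{(s^2-25k_v^2)(s^2-25l_v^2)} . \tag{2.7}
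$$

On the other hand, the functional equations of the three $L$-functions in (2.6) express $R(s)$ as a product of rational functions of $q_v^{-s}$, over the finite places of $S$. So, as $s\to+\infty$, the left side of (2.7) is a constant plus $O(2^{-s})$. A rational function with this property is constant.

The finite multiset of all $k_v^2$ and $l_v^2$ is thus stable under multiplication by $25$. Hence all $k_v$ and $l_v$ vanish. Base change does not alter the restriction of an archimedean parameter to $\mathbf C^*$, so the same conclusion holds over $F_0$.

This completes the proof of Theorem 0.3.1, and with it the proofs of Theorem 0.2.1 and Corollary 0.2.2.

**2.5.1. Remark.** By Proposition 1.6.1 and (2.6), the representation in case (b) is $s$-icosahedral in the sense of [Ra2]. The main theorem of that paper shows that it is tempered at all places, including those in $S$. Thus every integral $\pi$ satisfies the Ramanujan conjecture everywhere.
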